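\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb, amsmath, amsthm, mathtools}
\usepackage[left=2.5cm,right=2.5cm,top=2cm,bottom=2cm]{geometry}
\usepackage{enumerate}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{propA}[thmA]{Proposition}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{quA}[thmA]{Question}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}
\newcommand{\HHH}{\operatorname{H}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathrm{(T)}}
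\newcommand{\TT}{\mathrm{(T_2)}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\g}{\mathfrak{g}}

\begin{document}

\title{Stability, cup squares, and residually finite groups \\ without higher property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that lattices in $\Sp(n,1)$, $n \geq 3$, are Frobenius stable. They are residually finite and have property $\T$ but not $\TT$, which answers a question of Fournier-Facio. The key point is that the obstruction class to stability always has zero cup square. This also covers cocompact lattices in most semisimple Lie groups with property $\T$, and removes the congruence subgroup property from a theorem of Bader--Lubotzky--Sauer--Weinberger. A second construction gives residually finite stable groups with non-zero second cohomology for every unitary representation.
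\end{abstract}

\section{Introduction}

Write $\|X\| = \tr(X^*X)^{1/2}$ for the Frobenius norm of a complex matrix, and let $\Gamma$ be a countable group. Maps $\phi_n \colon \Gamma \to \U(d_n)$ form an \emph{asymptotic homomorphism} if
\[\|\phi_n(gh) - \phi_n(g)\phi_n(h)\| \to 0 \quad \text{for all } g, h \in \Gamma.\]
The group $\Gamma$ is \emph{Frobenius stable} if for each such sequence there are representations $\pi_n \colon \Gamma \to \U(d_n)$ with $\|\phi_n(g) - \pi_n(g)\| \to 0$ for all $g$. It is \emph{Frobenius approximable} if some asymptotic homomorphism keeps each non-trivial element away from the identity.

To our knowledge, Frobenius stability has so far been obtained in two ways. The first is cohomology vanishing. De Chiffre--Glebsky--Lubotzky--Thom showed that a finitely presented group is stable when $\HHH^2(\Gamma; V) = 0$ for all unitary representations $V$ \cite{DCGLT}. Lattices whose simple factors have rank at least three satisfy the slightly weaker \emph{property $\TT$} of Bader--Sauer: $\HHH^1$ and $\HHH^2$ vanish whenever $V^\Gamma = 0$ \cite{BS}. Bader--Lubotzky--Sauer--Weinberger deduced that they are stable, assuming the congruence subgroup property in the Hermitian case \cite{BLSW}. Recently Marchionna proved vanishing for certain simple Kac--Moody groups \cite{Mar}.

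The second way is to have no non-trivial approximable quotient at all. Fournier-Facio embedded every countable group into such a group, with property $\T$ and with $\HHH^2(\Gamma; V) \neq 0$ for every unitary representation $V \neq 0$ \cite[Theorem A]{FF}; see \cite{FFSS} for later non-approximable simple groups. These groups have no finite quotients, and he asked for a \emph{residually finite} stable group without $\TT$ \cite[Question E]{FF}\footnote{free groups fail $\TT$ already in degree one; the question is about degree two}. We show that some classical lattices are examples.

\begin{thmA}
\label{main}
Let $G$ be a connected semisimple Lie group with finite centre, no compact factors and property $\T$. Suppose that no simple factor of $G$ is locally isomorphic to one of
\begin{equation}
\label{list}
\SL_3(\R), \qquad \SL_3(\C), \qquad \Sp(2,1), \qquad \SO(2,n) \ (n \geq 3). \tag{$*$}
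\end{equation}
Let $\Gamma < G$ be a cocompact lattice, or an arbitrary lattice if $G = \Sp(n,1)$. Then $\Gamma$ is Frobenius stable, with a linear rate. If $G$ has a factor locally isomorphic to $\Sp(n,1)$ or $\SU(2,n)$, $n \geq 3$, then no finite index subgroup of $\Gamma$ has property $\TT$.

In particular, there exist hyperbolic, residually finite groups with property $\T$ that are Frobenius stable and do not virtually have property $\TT$.
\end{thmA}

The proof uses a new criterion for stability, which allows $\HHH^2$ to be non-zero. For a unitary representation $V$, the real part of the inner product defines a cup product
\[\smile \, \colon \HHH^2(\Gamma; V) \times \HHH^2(\Gamma; V) \to \HHH^4(\Gamma; \R).\]
Let us call $\Gamma$ \emph{anisotropic} if $\alpha \smile \alpha \neq 0$ for every unitary representation $V$ and every non-zero class $\alpha \in \HHH^2(\Gamma; V)$.

\begin{propA}
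\label{criterion}
Finitely presented anisotropic groups are Frobenius stable, with a linear rate.
\end{propA}

The criterion of \cite{DCGLT} is the case where there are no non-zero classes. The idea is the following. An almost representation defines an almost flat bundle, as in \cite{CGM}, whose curvature $\Theta$ is to first order the obstruction class of \cite{DCGLT}. The periods of $\tr(\Theta \wedge \Theta)$ lie in $4\pi^2\Z$. They are also bounded by a multiple of the squared Frobenius norm of $\Theta$, whatever the rank of the bundle, so they vanish. Characteristic classes have previously been used to prove \emph{instability} \cite{Dad, Gle}. Our use of them is modelled on the topological formula for the energy of an instanton, whose quaternionic version goes back to \cite{MCS}.

\begin{propA}
\label{lattices}
The lattices in Theorem \ref{main} are anisotropic. If $G$ has a factor locally isomorphic to $\Sp(n,1)$ or $\SU(2,n)$, $n \geq 3$, then they do not have property $\TT$.
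\end{propA}

\begin{proof}[Proof of Theorem \ref{main}]
Lattices are finitely presented, so $\Gamma$ is stable by Propositions \ref{criterion} and \ref{lattices}. The second statement is Proposition \ref{lattices}, applied to the finite index subgroups of $\Gamma$. Finally, a cocompact lattice in $\Sp(3,1)$ is hyperbolic, has property $\T$, and is residually finite because it is linear.
\end{proof}

It is conjectured in \cite{BLSW} that all irreducible higher rank lattices are Frobenius stable. Theorem \ref{main} confirms this for cocompact lattices in the rank two groups $\SU(2,n)$, $n \geq 3$, where $\TT$ fails. It also disposes of the possible exception in the main stability theorem of that paper.

\begin{corA}
\label{no CSP}
Let $G$ be a connected semisimple Lie group with finite centre, all of whose simple factors have real rank at least three. Then every irreducible lattice in $G$ is Frobenius stable.
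\end{corA}

\begin{proof}
The cocompact case is contained in Theorem \ref{main}. Non-cocompact lattices in $G$ have the congruence subgroup property \cite{Rag1, Rag2}, so they are covered by \cite{BLSW}.
\end{proof}

Two further features of \cite[Theorem A]{FF} are the non-vanishing for \emph{every} representation and the embedding statement. The former is compatible with residual finiteness, and also with hyperbolicity.

\begin{thmA}
\label{every V}
\leavevmode
\begin{enumerate}[(i)]
\item\label{RF} For every $m$, the group $\SL_m(\Z)$ embeds into a finitely presented, residually finite, Frobenius stable group $\Gamma$ with $\HHH^2(\Gamma; V) \neq 0$ for every unitary representation $V \neq 0$.
\item\label{hyp} Suppose that some hyperbolic group is not residually finite\footnote{such groups are constructed in the recent preprints \cite{OAI, LM}; nothing else in this paper depends on them}. Then every finitely generated group $C$ embeds into a group $\Gamma$ that is hyperbolic relative to $C$, has property $\T$, has no non-trivial Frobenius approximable quotient, and satisfies $\HHH^2(\Gamma; V) \neq 0$ for every unitary representation $V \neq 0$. The group $\Gamma$ is Frobenius stable, and it is finitely presented, or hyperbolic, if $C$ is.
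\end{enumerate}
\end{thmA}

Part \eqref{hyp} sharpens \cite[Theorem A]{FF}, where the peripheral subgroup has to be enlarged to contain a non-approximable group. The embedding statement, on the other hand, is false within the class of residually finite groups.

\begin{propA}
\label{countable}
There are only countably many finitely generated, residually finite, Frobenius stable groups. Hence some finitely generated residually finite group embeds into none of them.
\end{propA}

Our results leave two things open. The groups in Theorem \ref{every V}\eqref{RF} act on trees, so they do not have property $\T$. And we do not decide the stability of $\SL_3(\Z)$, the candidate proposed in \cite{FF}, or of other lattices in the groups \eqref{list}; see Remark \ref{sharp}.

\begin{quA}
Can a residually finite Frobenius stable group with property $\T$ have non-zero second cohomology for every non-zero unitary representation?
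\end{quA}

\section{The square of the obstruction class}

Let $\Gamma = \langle S \mid R \rangle$ be finitely presented, and let $F$ be the free group on $S$. For homomorphisms $\rho, \rho' \colon F \to \U(d)$, set
\[\df(\rho) \coloneqq \max_{r \in R} \|\rho(r) - 1\|, \qquad \dist(\rho, \rho') \coloneqq \max_{s \in S} \|\rho(s) - \rho'(s)\|.\]
We say that $\Gamma$ is stable \emph{with a linear rate} if there is $L > 0$, independent of $d$, such that each $\rho$ with $\df(\rho) \leq 1/L$ is within distance $L \df(\rho)$ of a representation of $\Gamma$. This implies Frobenius stability. All estimates below are independent of the dimension, because they only use the inequalities
\[\|X\|_{\mathrm{op}} \leq \|X\|, \qquad \|XYZ\| \leq \|X\|_{\mathrm{op}} \|Y\| \|Z\|_{\mathrm{op}}, \qquad |\tr(XY)| \leq \|X\| \|Y\|.\]

We recall the obstruction class from \cite[Section 3]{DCGLT}. Let $\rho_n \colon F \to \U(d_n)$ have defects $0 < \delta_n \to 0$, and let $\phi_n \colon \Gamma \to \U(d_n)$ be the composition of $\rho_n$ with a fixed set-theoretic section $\Gamma \to F$. For all $g, h \in \Gamma$ the sequence
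\[c_n(g,h) \coloneqq \delta_n^{-1}\big(\phi_n(g)\phi_n(h)\phi_n(gh)^{-1} - 1\big)\]
is bounded. Fix a non-principal ultrafilter $\mathcal{U}$, and let $V$ be the ultraproduct of the Hilbert spaces $(\C^{d_n \times d_n}, \|\cdot\|)$. Conjugation by $\phi_n(g)$ makes $V$ a unitary $\Gamma$-representation. Unitarity and associativity, expanded to first order in $\delta_n$, show that $c \coloneqq (c_n)_n$ has skew-Hermitian values and is a $2$-cocycle. We denote its class by $\alpha \in \HHH^2(\Gamma; V)$.

\begin{lemma}[\cite{DCGLT}]
\label{diminishing}
If $\alpha = 0$, then there are $\rho_n' \colon F \to \U(d_n)$ with $\dist(\rho_n, \rho_n') = O(\delta_n)$ and $\lim_{\mathcal{U}} \df(\rho'_n)/\delta_n = 0$.
\end{lemma}

\begin{proof}
Choose $\gamma \colon \Gamma \to V$ with $c(g,h) + \gamma(g) + g\gamma(h) - \gamma(gh) = 0$. Taking skew-Hermitian parts, we may represent $\gamma(g)$ by a bounded sequence of skew-Hermitian matrices $\gamma_n(g)$. Let $\psi_n(g) \coloneqq \exp(\delta_n \gamma_n(g))\phi_n(g)$. Then $\psi_n(g)\psi_n(h)\psi_n(gh)^{-1}$ equals
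\[1 + \delta_n\big(c_n(g,h) + \gamma_n(g) + \phi_n(g)\gamma_n(h)\phi_n(g)^{-1} - \gamma_n(gh)\big) + O(\delta_n^2),\]
which is $1 + o(\delta_n)$ along $\mathcal{U}$. So we can take $\rho'_n(s) \coloneqq \psi_n(s)$ for $s \in S$.
\end{proof}

The next lemma is the main new ingredient. It needs no further assumption on $\Gamma$.

\begin{lemma}
\label{square}
The obstruction class satisfies $\alpha \smile \alpha = 0$ in $\HHH^4(\Gamma; \R)$.
\end{lemma}

\begin{proof}
It suffices to show that $\alpha \smile \alpha$ vanishes on every class in $\HHH_4(\Gamma; \Z)$. Such a class is the image of an integral cycle $z = \sum z_\tau \tau$ under a map $Y \to B\Gamma$, where $Y$ is a finite simplicial complex that is a union of $4$-simplices. The map is encoded by labels $g_{vw} \in \Gamma$ on the oriented edges, with $g_{uv}g_{vw} = g_{uw}$ on each triangle. Order the $N$ vertices of $Y$, and orient the simplices accordingly. We take $n$ large and drop it from the notation. For adjacent vertices $v < w$ let $U_{vw} \coloneqq \phi(g_{vw})$ and $U_{wv} \coloneqq U_{vw}^*$, and let $U_{vv} \coloneqq 1$.

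\medskip

\emph{Step 1: a vector bundle on $Y$.} Let $\lambda_v$ be the barycentric coordinates, and put
\[s_v \coloneqq \lambda_v \Big(\sum_w \lambda_w^2\Big)^{-1/2}, \qquad t_v \coloneqq s_v^2, \qquad e \coloneqq (s_v s_w U_{vw})_{v,w}.\]
Note that $s_v s_w = 0$ if $v \neq w$ are not adjacent. So $e$ is a well-defined continuous function from $Y$ to the Hermitian matrices of size $Nd$, and it is smooth on each closed simplex.

Fix a $4$-simplex $\tau$, and name its vertices $0 < \cdots < 4$. On $\tau$, only the corresponding block of $e$, of size $5d$, is non-zero. Conjugating by the constant unitary $\operatorname{diag}(U_{0i})$ turns this block into $e_0 + \beta$, where
\[e_0 \coloneqq ss^*, \qquad \beta \coloneqq (s_i s_j b_{ij})_{i,j}, \qquad b_{ij} \coloneqq U_{0i}U_{ij}U_{j0} - 1,\]
and $s$ is the $5d \times d$ column with blocks $s_i \cdot 1$. We have
\begin{equation}
\label{b}
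b_{ij} = O(\delta), \qquad b_{0j} = b_{j0} = b_{jj} = 0, \qquad b_{ij}^* = b_{ji} = -b_{ij} + O(\delta^2).
\end{equation}
Here and below, $O(\cdot)$ bounds the Frobenius norm, and for functions on $\tau$ also that of any fixed number of derivatives. Since $s^*s = 1$, the matrix $e_0$ is a projection of rank $d$. So the spectrum of $e$ is within $O(\delta)$ of $\{0, 1\}$, and the spectral projection $p$ of $e$ for the interval $(1/2, \infty)$ has rank $d$. This gives a continuous map from $Y$ to the Grassmannian of $d$-planes in $\C^{Nd}$, smooth on each simplex.

Let $\Theta$ be the pullback of the curvature of the tautological bundle, with its standard connection. By Chern--Weil theory, $\tr(\Theta \wedge \Theta)$ is the pullback of a closed form representing $4\pi^2(2c_2 - c_1^2)$. Therefore
\begin{equation}
\label{integer}
\sum_\tau z_\tau \int_\tau \tr(\Theta \wedge \Theta) \in 4\pi^2 \Z.
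\end{equation}

\emph{Step 2: the curvature.} We work on $\tau$. On the circle $|\zeta - 1| = 1/2$, the resolvent $(\zeta - e_0)^{-1} = (\zeta - 1)^{-1}e_0 + \zeta^{-1}(1 - e_0)$ and its derivatives have operator norm bounded independently of $d$. Expanding $(\zeta - e_0 - \beta)^{-1}$ in a Neumann series and integrating over the circle, we get
\[p = e_0 + e_0\beta(1 - e_0) + (1 - e_0)\beta e_0 + O(\delta^2).\]
By \eqref{b} we have $s^*\beta s = \sum t_i t_j b_{ij} = O(\delta^2)$. Hence $f \coloneqq ps$ satisfies
\[f = s + \beta s + O(\delta^2), \qquad f^*f = 1 + O(\delta^2),\]
and in particular its columns are a frame for the image of $p$. The connection form in this frame is $A = (f^*f)^{-1}f^*df$. Using $s^*ds = 0$ and $d(s^*\beta s) = O(\delta^2)$, we compute
\[A = s^*\beta \, ds - ds^* \beta s + O(\delta^2) = \frac{1}{2}\sum_{i,j} (t_i \, dt_j - t_j \, dt_i) \, b_{ij} + O(\delta^2).\]
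It follows that
\[\Theta = dA + A \wedge A = 2\sum_{1 \leq i < j \leq 4} b_{ij} \, dt_i \wedge dt_j + O(\delta^2).\]
The map $\lambda \mapsto t$ is a self-homeomorphism of $\tau$, and an orientation-preserving diffeomorphism of its interior. So $dt_1 \wedge \cdots \wedge dt_4$ has integral $1/24$, and
\begin{equation}
\label{local}
\int_\tau \tr(\Theta \wedge \Theta) = \frac{1}{3}\tr(b_{12}b_{34} - b_{13}b_{24} + b_{14}b_{23}) + O(\delta^3).
\end{equation}
Thus the number in \eqref{integer} is $O(\delta^2)$, and so it is \emph{zero} for large $n$.

Let $B_{ij} \in V$ be represented by the sequence $b_{ij}/\delta$, and write $(\cdot, \cdot)$ for the real part of the inner product. On skew-Hermitian matrices, $(X, X') = -\tr(XX')$. Summing \eqref{local} over $z$, dividing by $\delta^2$ and passing to the ultralimit, we obtain
\begin{equation}
\label{pfaffian}
\sum_\tau z_\tau P(\tau) = 0, \qquad \text{where } P(\tau) \coloneqq (B_{12}, B_{34}) - (B_{13}, B_{24}) + (B_{14}, B_{23}).
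\end{equation}

\emph{Step 3: the cup product.} The pullback of $\alpha$ to $Y$ is represented by the simplicial cocycle with local coefficients whose value on $u < v < w$ is $c(g_{uv}, g_{vw})$, in the fibre over $u$. Trivialising the local system over $\tau$ from the vertex $0$, this is the alternating cochain
\[C_{ijk} = B_{ij} + B_{jk} + B_{ki}.\]
The cup product can be computed with any ordering of the vertices of $Y$. Averaging over all orderings gives
\[\langle \alpha \smile \alpha, z \rangle = \sum_\tau z_\tau \Alt (C_{012}, C_{234}),\]
where $\Alt$ is the signed average over the $120$ permutations of the indices. Expand $(C_{012}, C_{234})$ into nine terms. Four of them omit two indices, so they are killed by $\Alt$. The others are
\[(B_{12}, B_{34}), \quad (B_{20}, B_{34}), \quad (B_{01}, B_{23}), \quad (B_{01}, B_{34}), \quad (B_{01}, B_{42}),\]
and each of these is obtained from the first by an even permutation. As $B_{0j} = 0$, only the permutations fixing $0$ contribute to $\Alt(B_{12}, B_{34})$, which therefore equals $8P(\tau)/120$. Hence $\Alt(C_{012}, C_{234}) = P(\tau)/3$, and we conclude by \eqref{pfaffian}.
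\end{proof}

The passage from Lemma \ref{diminishing} to stability is due to \cite{DCGLT}, and the linear rate to \cite{MG}. We include the argument, since it is short.

\begin{proof}[Proof of Proposition \ref{criterion}]
Suppose that $\Gamma$ is not stable with a linear rate. Then there are $\rho_n^0 \colon F \to \U(d_n)$ with $\df(\rho_n^0) \leq 1/n$, at distance more than $n \df(\rho_n^0)$ from all representations of $\Gamma$. By compactness, we can choose $\rho_n$ minimising $\df(\rho) + \frac{1}{n}\dist(\rho, \rho_n^0)$. Comparing with $\rho = \rho_n^0$ gives $\delta_n \coloneqq \df(\rho_n) \leq 1/n$ and $\dist(\rho_n, \rho_n^0) \leq n\df(\rho_n^0)$, so $\delta_n > 0$. By minimality and the triangle inequality,
\[\df(\rho) \geq \delta_n - \tfrac{1}{n}\dist(\rho, \rho_n) \quad \text{for all } \rho \colon F \to \U(d_n).\]
This is incompatible with the conclusion of Lemma \ref{diminishing}, so $\alpha \neq 0$. By Lemma \ref{square}, $\Gamma$ is not anisotropic.
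\end{proof}

\begin{remark}
Glebe showed that a finitely generated group is not Frobenius stable if it has a non-torsion class of the form $a \smile b$, with $a, b \in \HHH^1(\Gamma; \Z)$ \cite{Gle}. Such classes have square zero, in accordance with Proposition \ref{criterion}.
\end{remark}

\section{Anisotropic lattices}

Let $G$ and $\Gamma$ be as in Theorem \ref{main}. Restriction to a finite index subgroup is injective on unitary cohomology, so anisotropy passes to finite index overgroups. By Shapiro's lemma, so does the failure of $\TT$. Neither is affected by quotienting out a finite normal subgroup $Z$, since $\HHH^*(\Gamma; V) = \HHH^*(\Gamma/Z; V^Z)$. We may therefore assume that $G = \prod G_i$ is adjoint and that $\Gamma$ is torsion-free.

Let $K < G$ be a maximal compact subgroup, with Cartan decomposition $\g = \mathfrak{k} \oplus \p$, and let $M \coloneqq \Gamma \backslash G / K$. We identify $\p = \bigoplus \p_i$ with its dual. For an irreducible unitary representation $\pi$ of $G$ on which the Casimir operator vanishes, we have
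\[\HHH^j(\g, K; \pi) = \operatorname{Hom}_K(\Lambda^j \p, \pi) = (\Lambda^j \p \otimes \pi)^K\]
by \cite[II.3]{BW}. These representations are described by Vogan--Zuckerman. Fix a Cartan subalgebra $\mathfrak{t} \subset \mathfrak{k}$. For $x \in i\mathfrak{t}$, let $\p_x \subset \p_\C$ be the sum of the positive eigenspaces of $\operatorname{ad} x$, and let $R(x)$ be its dimension. To $x$ is associated an irreducible representation $A_x$, which is unitary \cite{Vog}, and the following hold \cite[Sections 2--4 and Table 8.2]{VZ}; see also \cite[Appendix A]{BS}.
\begin{enumerate}[(a)]
\item\label{VZa} The irreducible unitary representations with non-zero $(\g, K)$-cohomology are the $A_x$. Moreover, $A_x$ is trivial if and only if $R(x) = 0$.
\item\label{VZb} The cohomology of $A_x$ vanishes below degree $R(x)$. In degree $R(x)$ it is spanned by a single map $\Lambda^{R(x)}\p_\C \to A_x$, which factors through the orthogonal projection onto the $K$-submodule generated by the line $\Lambda^{R(x)}\p_x$.
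\item\label{VZc} For a simple group with property $\T$, the function $R$ does not take the value $1$. It takes the value $2$ exactly for the groups locally isomorphic to one in \eqref{list}, or to $\Sp(n,1)$ or $\SU(2,n)$ with $n \geq 3$.
\end{enumerate}

\begin{lemma}
\label{definite}
There are a $K$-invariant subspace $W \subset \Lambda^2 \p$ and a $K$-invariant $4$-form $\Omega \in \Lambda^4 \p$ with the following properties.
\begin{enumerate}[(i)]
\item\label{positive} $\langle \beta \wedge \beta, \Omega \rangle > 0$ for every non-zero $\beta \in W$.
\item\label{types} $(\Lambda^2 \p \otimes \pi)^K \subset W \otimes \pi$ for every irreducible unitary representation $\pi$ on which the Casimir operator vanishes.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{VZa}--\eqref{VZc}, property \eqref{types} holds provided that $W$ contains the invariant $2$-forms, and $W_\C$ contains the lines $\Lambda^2\p_x$ with $R(x) = 2$. The invariant $2$-forms are spanned by the K\"ahler forms of the Hermitian factors. Since $R$ is additive over the factors and is never $1$, each of the lines also comes from a single factor. So it suffices to find $W_i$ and $\Omega_i$ for each $G_i$, and to take $W \coloneqq \bigoplus W_i$ and $\Omega \coloneqq \sum \Omega_i$. We assume from now on that $G$ is simple.

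We will use the pointwise Hodge--Riemann relations. On a Hermitian vector space of complex dimension $m$ with K\"ahler form $\omega$, write a real $2$-form as $\beta = \beta_0 + \beta' + \beta''$, where $\beta_0 \in \R\omega$, the form $\beta'$ has type $(2,0) + (0,2)$, and $\beta''$ is primitive of type $(1,1)$. Then
\begin{equation}
\label{HR}
\langle \beta \wedge \beta, \omega^2 \rangle = 2\big((m-1)|\beta_0|^2 + |\beta'|^2 - |\beta''|^2\big).
\end{equation}

Suppose first that $R$ does not take the value $2$. If $G$ is Hermitian, take $W = \R\omega$ and $\Omega = \omega^2$. Otherwise take $W = 0$ and $\Omega = 0$.

Next let $G$ be locally $\SU(2,n)$ with $n \geq 3$. In the usual coordinates $x = (a_1, a_2; b_1, \ldots, b_n)$, the eigenvalues of $\operatorname{ad} x$ are $a_i - b_j$ on the holomorphic part of $\p_\C$, and $b_j - a_i$ on the antiholomorphic part. So $R(x)$ counts the pairs with $a_i \neq b_j$. If $a_1 \neq a_2$, then $R(x) \geq n \geq 3$. Hence $R(x) = 2$ forces $a_1 = a_2$, with exactly one $b_j$ different from this value. Then $\Lambda^2\p_x$ has type $(2,0)$ or $(0,2)$. By \eqref{HR}, we can take $W = \{\beta : \beta'' = 0\}$ and $\Omega = \omega^2$.

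Finally let $G$ be locally $\Sp(n,1)$ with $n \geq 3$. Then $K$ is locally $\Sp(n) \times \Sp(1)$, and $\p_\C = \C^{2n} \otimes \C^2$. Up to the Weyl group, $x = (a_1, \ldots, a_n; b)$ with $a_1 \geq \cdots \geq a_n \geq 0$ and $b \geq 0$, and the eigenvalues are $\pm a_i \pm b$. If $b > 0$, then $R(x) \geq n \geq 3$. Hence $R(x) = 2$ forces $a_1$ to be the only non-zero coordinate. Then $\p_x = \ell \otimes \C^2$ for a line $\ell$, and $\Lambda^2\p_x$ is fixed by $\Sp(1)$. Let $W$ be the space of $\Sp(1)$-invariant $2$-forms, and let $\omega_1, \omega_2, \omega_3$ be the K\"ahler forms of the three standard complex structures on $\p \cong \mathbb{H}^n$ given by $\Sp(1)$. A form $\beta \in W$ has type $(1,1)$ for each of them. It is orthogonal to each $\omega_k$, since these span a non-trivial irreducible $\Sp(1)$-module. So the $K$-invariant form $\Omega = -(\omega_1^2 + \omega_2^2 + \omega_3^2)$ satisfies $\langle \beta \wedge \beta, \Omega \rangle = 6|\beta|^2$ by \eqref{HR}.
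\end{proof}

Now let $V$ be a unitary $\Gamma$-representation. Since a cocycle has countably many values, we may assume that $V$ is separable. By de Rham's theorem, $\HHH^*(\Gamma; V)$ is computed by smooth forms on $M$ with values in the associated flat bundle. The cup product corresponds to the real form $(\eta \wedge \eta')$, obtained by pairing the coefficients with the real part of the inner product.

The next lemma is only needed in the non-cocompact case. There $M$ is the union of a compact core $M_0$ and finitely many cusps $E \times [0, \infty)$, with metric $dt^2 + e^{-2t}g_1 + e^{-4t}g_2$, where $g_1$ and $g_2$ have ranks $4n-4$ and $3$. A smooth $k$-form is \emph{moderate} if its pointwise norm is $O(e^{2kt})$. If $M$ is compact, then $M_0 \coloneqq M$ and all smooth forms are moderate.

\begin{lemma}
\label{cusps}
Every cohomology class has a moderate representative. Moderate $2$-forms are in $L^2$, and if exact they have a smooth primitive in $L^2$. Moderate $4$-forms are in $L^1$, and if exact they have a smooth primitive in $L^1$.
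\end{lemma}

\begin{proof}
Let $r \colon M \to M$ be the identity on $M_0$, and $r(y,t) = (y, \kappa(t))$ on the cusps, where $0 \leq \kappa(t) \leq t$ is smooth, equal to $t$ near $0$, and constant for $t \geq 1$. Then $r$ is homotopic to the identity, has compact image, and $|dr| = O(e^{2t})$. So $r^*\eta$ is moderate for every smooth $\eta$, which proves the first claim. If $\eta = d\gamma$ is a moderate $k$-form, integration along the vertical lines gives
\[\eta = d(r^*\gamma + H\eta), \qquad H\eta \coloneqq \int_{\kappa(t)}^t \iota_{\partial_u}\eta \, du.\]
At height $t$, the norm of $H\eta$ is at most a constant times $\int_0^t e^{2(k-1)(t-u)}e^{2ku} \, du$. So the primitive is $O(e^{2kt})$. The integrability claims follow, because the volume density is $e^{-(4n+2)t}$ and $4n + 2 > 8$.
\end{proof}

We also need that $\HHH^2(\Gamma; V)$ is Hausdorff. This is a known consequence of property $\T$ \cite{BS2}, and we recall the proof.

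\begin{lemma}
\label{closed}
For a finite triangulation of $M_0$, the simplicial $2$-coboundaries with local coefficients in $V$ form a closed subspace of the $2$-cochains.
\end{lemma}

\begin{proof}
Otherwise there are $1$-cochains of norm one, orthogonal to all cocycles, whose coboundaries tend to zero. They define a non-zero $1$-cocycle with coefficients in an ultrapower $V'$ of $V$, which is orthogonal to all coboundaries. So $\HHH^1(\Gamma; V') \neq 0$, contradicting property $\T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lattices}]
The form $\Omega$ of Lemma \ref{definite} defines a parallel form on $M$. So $*\Omega$ is closed and bounded, and
\[Q(\eta, \eta') \coloneqq \int_M (\eta \wedge \eta') \wedge *\Omega\]
is a bounded symmetric bilinear form on the $V$-valued $2$-forms in $L^2$. Since $M$ is complete, Stokes' theorem holds for integrable forms with integrable differential \cite{Gaf}.

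Let $0 \neq \alpha \in \HHH^2(\Gamma; V)$ be represented by a moderate form $\eta$. Let $\Delta$ be the Hodge Laplacian, and let $\eta_T \coloneqq e^{-T\Delta}\eta$. Then $\eta - \eta_T = d\xi_T$, where $\xi_T \coloneqq \int_0^T d^*\eta_u \, du$ is in $L^2$. By the spectral theorem, as $T \to \infty$ the forms $\eta_T$ converge in $L^2$ to a harmonic form $h$, and $\Delta^k\eta_T \to 0$ for all $k \geq 1$. Locally $\Delta$ is the scalar Laplacian tensored with the identity of $V$, so the usual elliptic estimates apply. They show that $\eta_T \to h$ uniformly on $M_0$, and that $\xi_T$ is smooth, as it is coclosed with smooth differential.

Integrating over the simplices of $M_0$, the forms $\eta_T$ give simplicial cocycles representing $\alpha$. By Lemma \ref{closed}, their limit represents $\alpha$ too, and so $h \neq 0$. By Stokes' theorem $Q(d\xi_T, \eta + \eta_T) = 0$, hence
\[Q(\eta, \eta) = \lim_{T \to \infty} Q(\eta_T, \eta_T) = Q(h,h).\]

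Let $\mathcal{H}$ be the unitary representation of $G$ induced from $V$, and view $h$ as an element of $(\Lambda^2\p \otimes \mathcal{H})^K$. By Kuga's lemma, it is annihilated by the Casimir operator \cite[II.2]{BW}. Decompose $\mathcal{H}$ as a direct integral of irreducible representations. Almost every non-zero component of $h$ belongs to a representation on which the Casimir operator vanishes. So Lemma \ref{definite}\eqref{types} gives $h \in W \otimes \mathcal{H}$, that is, $h$ takes values in $W \otimes V$ at every point. Expanding in a real orthonormal basis of $V$, we can write $(h \wedge h) = \sum_k h_k \wedge h_k$ pointwise, with $h_k \in W$. Now Lemma \ref{definite}\eqref{positive} gives $Q(h,h) > 0$.

If $\alpha \smile \alpha$ were zero, the moderate $4$-form $(\eta \wedge \eta)$ would have an integrable primitive by Lemma \ref{cusps}. Then $Q(\eta, \eta) = 0$ by Stokes' theorem, a contradiction. So $\Gamma$ is anisotropic.

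\medskip

Suppose now that some $G_i$ is locally $\Sp(n,1)$ or $\SU(2,n)$, $n \geq 3$. Choose $x$ in this factor with $R(x) = 2$, and let $V$ be the restriction of $A_x$ to $\Gamma$. The projection of $\Gamma$ to $G_i$ is unbounded, so $V^\Gamma = 0$ by the Howe--Moore theorem. A non-zero element of $(\Lambda^2\p \otimes A_x)^K$ defines a $G$-equivariant $2$-form on $G/K$, which is closed and coclosed \cite[II.3]{BW}. It descends to a $V$-valued form $h$ on $M$ of constant non-zero norm. If $h$ were exact, it would have a primitive in $L^2$ by Lemma \ref{cusps}. Being coclosed, it would then be orthogonal to itself. So $\HHH^2(\Gamma; V) \neq 0$.
\end{proof}

\begin{remark}
\label{sharp}
The list \eqref{list} cannot be shortened in Proposition \ref{lattices}. For a cocompact lattice, a non-zero equivariant harmonic $2$-form $h$ as above defines a non-zero class, whose square is represented by the invariant form $(h \wedge h)$. For $\SL_3(\R)$ and $\SL_3(\C)$ there are no non-zero invariant $4$-forms, because the compact duals $\SU(3)/\SO(3)$ and $\SU(3)$ have no real cohomology in degree four. For $\Sp(2,1)$, the equation $R(x) = 2$ has the second solution $a_1 = a_2 = b$, and the two squares are multiples of $\Omega$ of opposite signs. For $\SO(2,n)$, there is a primitive $h$ of type $(1,1)$ whose square is a negative multiple of $\omega^2$. In the last two cases, a suitable direct sum has square zero. This does not show that these lattices are unstable, since a class of square zero need not come from an asymptotic homomorphism.
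\end{remark}

\section{Non-vanishing for every representation}

For Theorem \ref{every V}\eqref{RF} we amalgamate over a free group, which creates second cohomology. Stability survives because the relevant representations of this free group have a uniform spectral gap. Spectral gap is a standard tool for correcting almost intertwiners, see for instance \cite{Ioa}.

\begin{proof}[Proof of Theorem \ref{every V}\eqref{RF}]
We may assume that $m \geq 4$, so that $\Lambda \coloneqq \SL_m(\Z)$ is Frobenius stable \cite{BLSW}. Let $\Sigma$ be the principal congruence subgroup of level $3$ in $\SL_2(\Z)$, placed in the top left corner of $\Lambda$. It is free on three generators $s_1, s_2, s_3$, so the double $\Gamma \coloneqq \Lambda \ast_\Sigma \Lambda$ is finitely presented.

An element of $\Lambda \setminus \Sigma$ stays outside the image of $\Sigma$ in $\SL_m(\Z/q)$ for all sufficiently divisible $q$. So by the normal form theorem, each non-trivial element of $\Gamma$ survives in the double of some $\SL_m(\Z/q)$ over the image of $\Sigma$. These doubles are virtually free, hence $\Gamma$ is residually finite.

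Let $V \neq 0$ be a unitary $\Gamma$-representation. Since $\Lambda$ has property $\T$, the Mayer--Vietoris sequence embeds $\HHH^1(\Sigma; V)$ into $\HHH^2(\Gamma; V)$. Now $\HHH^1(\Sigma; V)$ is the cokernel of the map $V \to V^3$, $v \mapsto ((s_i - 1)v)_i$. If this map were onto, the normal operator $s_1 - 1$ would be onto, hence injective. But then $(0, w, 0)$ would not be in the image for $w \neq 0$. So $\HHH^2(\Gamma; V) \neq 0$.

Finally, let $(\phi_n)_n$ be an asymptotic homomorphism of $\Gamma$. Its restrictions to the two copies of $\Lambda$ are close to representations $\pi_n$ and $\pi_n'$, and $\varepsilon_n \coloneqq \max_i \|\pi_n(s_i) - \pi_n'(s_i)\| \to 0$. Finite-dimensional unitary representations of $\Lambda$ factor through congruence quotients \cite[Section 16]{BMS}. So the same is true of the unitary representation of $\Sigma$ on $\C^{d_n \times d_n}$ given by $g \cdot X = \pi_n(g) X \pi_n'(g)^{-1}$. By Selberg's theorem \cite[Chapter 4]{Lub}, there is a constant $L$ such that, in any such representation of $\Sigma$, each vector $\xi$ is within $L \max_i \|s_i \xi - \xi\|$ of an invariant one. Taking $\xi$ to be the identity matrix, we find $X_n$ intertwining $\pi_n'|_\Sigma$ with $\pi_n|_\Sigma$, such that $\|X_n - 1\| \leq L\varepsilon_n$.

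For large $n$, the matrix $X_n$ is invertible, and its polar part $U_n$ is again an intertwiner. Since $U_n$ is the unitary closest to $X_n$, we have $\|U_n - 1\| \leq 2L\varepsilon_n$. The representations $\pi_n$ and $U_n \pi_n' U_n^{-1}$ agree on $\Sigma$, so they define representations of $\Gamma$, and these are close to $(\phi_n)_n$.
\end{proof}

For part \eqref{hyp} we use a classical lemma from the proof of Jordan's theorem: in a finite subgroup of $\U(d)$, any two elements at Frobenius distance less than $1/2$ from the identity commute \cite[Section 36]{CR}.

\begin{lemma}
\label{jordan}
Let $\Lambda$ be a finitely generated Frobenius stable group, all of whose finite-dimensional unitary representations have finite image. Let $\bar{\Lambda}$ be a finitely presented quotient of $\Lambda$ with no non-trivial finite quotient. Then every asymptotic homomorphism of $\bar{\Lambda}$ converges pointwise to the identity.
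\end{lemma}

\begin{proof}
Write $\bar{\Lambda} = \Lambda/N$, where $N$ is normally generated by $w_1, \ldots, w_k$. The pullback to $\Lambda$ of an asymptotic homomorphism is close to representations $\pi_n$, and $\|\pi_n(w_j) - 1\| \to 0$ for each $j$. For large $n$, all conjugates of the $\pi_n(w_j)$ in the finite group $\pi_n(\Lambda)$ commute, so $\pi_n(N)$ is abelian. Moreover $\pi_n(\Lambda)/\pi_n(N)$ is a finite quotient of $\bar{\Lambda}$, so $\pi_n(\Lambda) = \pi_n(N)$. By the assumption on representations, the abelianisation of $\Lambda$ is finite. Hence the $\pi_n(w_j)$ have bounded order, and so they are trivial for large $n$. Then $\pi_n$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{every V}\eqref{hyp}]
Let $\Lambda$ be a non-cocompact lattice in $\Sp(3,1)$. It is Frobenius stable by Theorem \ref{main}. Its finite-dimensional unitary representations have finite image, by superrigidity \cite{Cor, GS}; see \cite[Chapter 16]{WM}. It is hyperbolic relative to its virtually nilpotent cusp subgroups, so Dehn filling gives a non-elementary hyperbolic quotient $\Lambda_1$ \cite{Osi1}.

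By the hypothesis and \cite{KW}, there is a non-trivial hyperbolic group $\Lambda_2$ with no non-trivial finite quotient, and it is necessarily non-elementary. By \cite{Ols}, the groups $\Lambda_1$ and $\Lambda_2$ have a common non-elementary hyperbolic quotient $\bar{\Lambda}$. We may assume that $\bar{\Lambda}$ has no non-trivial finite normal subgroup. It has property $\T$, and Lemma \ref{jordan} applies to it.

The remaining steps are those of \cite{FF}. Small cancellation theory \cite{Osi2}, in the form of \cite[Proposition 2.3]{FF} applied to generators of $C$ in $\bar{\Lambda} \ast C$, gives a quotient $\Gamma_1$ of $\bar{\Lambda}$ that contains $C$, is non-elementary hyperbolic relative to $C$, and has no non-trivial finite normal subgroup. By \cite[Proposition C and Lemma 3.1]{FF}, such a group with property $\T$ has a quotient $\Gamma$ that still contains $C$, is hyperbolic relative to $C$, and satisfies $\HHH^2(\Gamma; V) \neq 0$ for every unitary representation $V \neq 0$.

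Since $\Gamma$ is a quotient of $\bar{\Lambda}$, it has property $\T$ and all of its asymptotic homomorphisms converge to the identity. So it is stable and has no non-trivial approximable quotient. Lastly, a group that is hyperbolic relative to a finitely presented, or hyperbolic, subgroup is itself finitely presented, or hyperbolic.
\end{proof}

\begin{proof}[Proof of Proposition \ref{countable}]
Let $\Gamma = F/N$ be residually finite and Frobenius stable, where $F$ is free on a finite set $S$. Enumerate $N = \{r_1, r_2, \ldots\}$, and let $\Gamma_k \coloneqq \langle S \mid r_1, \ldots, r_k \rangle$. Suppose that each $\Gamma_k$ has a finite-dimensional unitary representation $\rho_k$ that is non-trivial on some $w_k \in N$. Replacing $\rho_k$ by a direct sum of copies of itself, we may assume that $\|\rho_k(w_k) - 1\|$ exceeds the word length of $w_k$. Then $\dist(\rho_k, \pi) > 1$ for every representation $\pi$ of $\Gamma$ of the same dimension. But composing the $\rho_k$ with a section $\Gamma \to F$ gives an asymptotic homomorphism, which contradicts stability.

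So for some $k$, all finite quotients of $\Gamma_k$ factor through $\Gamma$. Then $\Gamma$ is the largest residually finite quotient of the finitely presented group $\Gamma_k$, which leaves countably many possibilities. Each of them has countably many finitely generated subgroups, whereas there are uncountably many finitely generated residually finite groups \cite{Neu}.
\end{proof}

\end{document}
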